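\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{hypothesis}[subsection]{Hypothesis}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}

\def\calO{\mathcal O}\def\CC{\mathbb C}\def\QQ{\mathbb Q}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\AAA{\mathbb A}
\def\gothm{\mathfrak m}\def\gotha{\mathfrak a}\def\gothg{\mathfrak g}
\def\gothn{\mathfrak n}\def\gotht{\mathfrak t}\def\gothd{\mathfrak d}
\def\tH{\widetilde{\mathrm H}}\def\rmS{\mathrm S}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
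\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{An asymptotic ghost theorem for groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $U_p$-slopes of overconvergent automorphic forms on a reductive group of arbitrary rank, as the weight runs over an open unit disk. We define a ghost polygon from the roots of the group and a logarithmic potential on the disk, and prove by a local argument that it bounds the Newton polygon from below at every weight. For definite symplectic and odd orthogonal groups we prove, using the endoscopic classification, that the two polygons are asymptotic at all weights outside a set of Hausdorff dimension zero. This gives a $p$-adic Weyl law with a power saving, both at the center of the disk and near its boundary.
\end{abstract}

\maketitle
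\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, and normalize the valuation $v$ of $\CC_p$ by $v(p)=1$. The \emph{slopes} of a space of overconvergent automorphic forms are the valuations of the nonzero eigenvalues of $U_p$. For modular forms, Bergdall and Pollack \cite{BP1,BP2} predicted the slopes at all weights by means of an explicit \emph{ghost series}. Liu, Truong, Xiao and Zhao recast this as a conjecture on representations of $\GL_2(\QQ_p)$ in \cite{LTXZ1}, and proved it for reducible and sufficiently generic residual representations in \cite{LTXZ2}; see also \cite{Wang}. They point out in \cite[\S\,2]{LTXZ1} that they know no extension of this framework to other groups.

\begin{question}
On a group of higher rank, how large is the $n$th slope, and how does it depend on the weight?
\end{question}

We answer this to first order in $n$ for symplectic and odd orthogonal groups, and prove one half of the answer for all groups.

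Let $G$ be an unramified connected reductive group over $\QQ_p$, with a Borel subgroup $TN$. Let $\Phi^+$ be the set of absolute roots of $T$ in $N$, and assume $d:=\#\Phi^+\ge1$. Let $I$ be an Iwahori subgroup containing $T(\ZZ_p)$, or the pro-$p$ radical of one, and put $T^\circ=I\cap T(\QQ_p)$. Fix $t\in T(\QQ_p)$ with $v(\alpha(t))>0$ for all $\alpha\in\Phi^+$. The associated operator $U_t$ plays the role of $U_p$. Let $\calO$ be the ring of integers of a sufficiently large finite extension $E$ of $\QQ_p$. The next definition is modeled on \cite{LTXZ1}.

\begin{definition}
A \emph{free augmented module of rank $r\geq 1$} is a free right $\calO\llbracket I\rrbracket$-module $\tH$ of rank $r$, with a continuous $\calO$-linear action of $G(\QQ_p)$ extending that of $I$.
\end{definition}

For each continuous character $\kappa$ of $T^\circ$, such a module has a space of overconvergent forms of weight $\kappa$ (see \S\,\ref{S:forms}). We let $\kappa$ vary in a disk.

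\begin{hypothesis}\label{H:omega}
We fix a dominant weight $\lambda_0$, and a dominant character $\omega:T\to\mathbb G_m$ defined over $\QQ_p$ such that $p\nmid\langle\omega,\alpha^\vee\rangle$ for all $\alpha\in\Phi^+$.
\end{hypothesis}

If $p$ is at least the Coxeter number of every simple factor of $G$, one can take $\omega$ to be the sum of the positive roots. For $w\in\gothm_{\CC_p}$ put
\[
\kappa_w(\tau)=\lambda_0(\tau)\,(1+w)^{\log\omega(\tau)/p}\qquad(\tau\in T^\circ).
\]
For an integer $k\geq 0$ divisible by $p-1$, the point $w_k=\exp(pk)-1$ gives the algebraic weight $\lambda_0+k\omega$. These points are dense in $p\ZZ_p$. The characteristic power series of $U_t$ in weight $\kappa_w$ has the form
\[
C(w,X)=\sum_{n\ge0}c_n(w)X^n,\qquad c_n\in\calO\llbracket w\rrbracket.
\]
Let $Z(w,s)$ be the number of its slopes that are at most $s$, counted with multiplicity.

\begin{definition}
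Let $h_1\le h_2\le\cdots$ list the numbers $\sum_\alpha m_\alpha v(\alpha(t))$, where each $(m_\alpha)\in\ZZ_{\ge0}^{\Phi^+}$ is used $r$ times. Put $H(n)=h_1+\dots+h_n$, and
\[
u(w)=\frac{p-1}p\int_{p\ZZ_p}v(w-b)\,db,
\]
where $db$ is the Haar probability measure. The \emph{ghost polygon} at $w$ is the polygon through the points $(n,u(w)H(n))$.
\end{definition}

We have $0<u(w)\le1$, with $u(w)=1$ on $p\ZZ_p$ and $u(w)=\frac{p-1}pv(w)$ when $v(w)<1$. Counting lattice points in a simplex gives
\begin{equation}\label{E:simplex}
\#\{n: h_n\le s\}=\gamma s^d+O(1+s^{d-1}),\qquad \gamma:=\frac{r}{d!\,\prod_{\alpha\in\Phi^+}v(\alpha(t))}.
\end{equation}

\subsection{Main results of this paper}
The first result is local and holds for every $G$ as above.

\begin{theorem}\label{T:local}
Let $\tH$ be a free augmented module.
\begin{enumerate}
\item For every $w\in\gothm_{\CC_p}$, the Newton polygon of $C(w,-)$ lies on or above the ghost polygon at $w$.
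\item For all $w\in\gothm_{\CC_p}$ outside a set of Hausdorff dimension zero,
\[
s^d(\ln s)^{-2d}\ll_w Z(w,s)\ll_w s^d\qquad(s\to\infty).
\]
\end{enumerate}
\end{theorem}

Now let $F$ be a totally real field. By a \emph{definite classical group} $\mathbf G$ over $F$ we mean one of the following:
\begin{itemize}
\item the special orthogonal group of a totally definite quadratic space of odd dimension;
\item an inner form of a symplectic group, compact at the infinite places and split at the finite places.
\end{itemize}
Suppose that $G=(\Res_{F/\QQ}\mathbf G)_{\QQ_p}$ is unramified, and let $K^p$ be a neat tame level. The completed homology $\tH=\calO\llbracket\mathbf G(F)\backslash\mathbf G(\AAA_{F,f})/K^p\rrbracket$ is a free augmented module. Its rank $r$ is the class number of level $K^pI$.

\begin{theorem}[Asymptotic ghost theorem]\label{T:main}
Let $\tH$ be the completed homology of a definite classical group. For all $w\in\gothm_{\CC_p}$ outside a set of Hausdorff dimension zero,
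\[
Z(w,s)=\gamma\,\Big(\frac s{u(w)}\Big)^d+O_w\big(s^{d-1/25}\big)\qquad(s\to\infty).
\]
In particular, the $n$th slope of $C(w,-)$ is asymptotic to the $n$th slope $u(w)h_n$ of the ghost polygon.
\end{theorem}

There is no hypothesis on residual Galois representations. The exceptional set meets $p\ZZ_p$ in a set of measure zero. For example, take $\mathrm{SO}(5)$ over $\QQ$, a good prime $p\ge5$, and $t$ with $v(\alpha(t))=1$ for both simple roots. Then the $n$th slope is asymptotic to $u(w)(144\,n/r)^{1/4}$.

As $t$ varies, the slopes of a finite slope eigensystem define a vector in the real span $\gotha^*$ of the $\QQ_p$-rational characters of $T$. We call it the \emph{slope vector}.

\begin{corollary}\label{C:main}
Keep the setting of Theorem~\ref{T:main}.
\begin{enumerate}
\item \textup{(Joint distribution)} For $w$ outside a set of Hausdorff dimension zero, divide the slope vectors at $w$ by $u(w)s$ and give each of them mass $s^{-d}$. As $s\to\infty$, these measures converge vaguely to $r$ times the image of Lebesgue measure under
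\[
\RR_{\ge0}^{\Phi^+}\to\gotha^*,\qquad(m_\alpha)\mapsto\sum m_\alpha\alpha .
\]
\item \textup{(Ghost zeros)} There are integers $n_s\sim\gamma s^d$ with the following property. For each $b\in p\ZZ_p$ and integer $j\ge1$, the number of zeros $z$ of $c_{n_s}$ with $v(z-b)\ge j$ is asymptotic to $(p-1)p^{-j}H(n_s)$.
\item \textup{(Classical forms)} Let $s=s(K)$ be integers with $s\to\infty$ and $s^{d+1}=o(K)$. For all but $o(K)$ of the integers $0\leq k\le K$ divisible by $p-1$, the space of classical forms of weight $\lambda_0+k\omega$ and level $K^pI$ has $\gamma s^d+O(s^{d-1/25})$ slopes that are at most $s$.
\end{enumerate}
\end{corollary}

\begin{remark}
We state the limits of these results.
\begin{enumerate}
\item Unlike the theorem of \cite{LTXZ2}, they are asymptotic. We cannot decide whether a given weight is exceptional, and we do not determine the distribution of all classical slopes at Iwahori level.
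\item Theorem~\ref{T:main} uses the endoscopic classification \cite{Arthur,Ishimoto,Taibi}. It therefore inherits the dependence of that work on the twisted weighted fundamental lemma, as explained in \cite{AGIKMS}. Theorem~\ref{T:local} does not.
\item The classification enters only through the properties in \S\,\ref{S:inputs}. The proof applies to any definite group for which these are known. We do not know whether Theorem~\ref{T:main} holds for every free augmented module.
\end{enumerate}
\end{remark}

\subsection{Relation with earlier results on slopes}
Lower bounds for the Newton polygon of $U_p$ go back to Wan \cite{Wan} for modular forms. In higher rank they were given by Chenevier \cite{Chenevier} and by Johansson and Newton \cite{JN}. The closest earlier work is that of Ye \cite{Ye}, who found the growth exponent $1+1/d$ of the Newton polygon near the boundary of weight space for definite unitary groups, with different constants in the upper and lower bounds. The analogy between counting slopes and Weyl's law is discussed for $\GL_2$ by Calegari \cite{Calegari}.

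\subsection{Relation to the spectral halo}
When $v(w)<1$, Theorem~\ref{T:main} says that the $n$th slope is asymptotic to $\frac{p-1}ph_n\,v(w)$. This is an asymptotic form of the halo theorems of \cite{LWX} and \cite{RZ}. The factor $\frac{p-1}p$ agrees with the degree increments of the ghost series computed in \cite[\S\,4]{LTXZ1}. Here it arises as the inverse of the mean of $v$ on $p\ZZ_p$.

\subsection*{Roadmap of the paper}
Section~\ref{Sec:forms} sets up abstract forms and a family of norms on them, indexed by an apartment. In Section~\ref{Sec:lower} we factor $U_t$ along a segment of the apartment and prove Theorem~\ref{T:local}\,(1). Section~\ref{Sec:wild} produces small slopes at classical weights with a wildly ramified character. The use of such weights comes from \cite{WXZ,LWX,Ye}. For $\GL_2(\QQ_p)$, the Atkin--Lehner involution forces the Newton polygon to touch its lower bound there. For general groups this argument loses a constant factor. We instead compare $U_t$ with its high powers, which requires a bound on congruences between eigenforms. Section~\ref{Sec:global} derives that bound from Rankin--Selberg theory and the product formula. Section~\ref{Sec:disk} spreads the resulting near-equality from one weight to the whole disk by a Harnack inequality.

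\subsection*{Notation}
\begin{enumerate}
\item We write $\log$ for the $p$-adic logarithm and $\ln$ for the real one. We enlarge $E$ whenever convenient.
\item Implied constants may depend on $G$, $\tH$, $t$, $\lambda_0$ and $\omega$.
\item We put $e=\sum_{\alpha\in\Phi^+}v(\alpha(t))$. Each $v(\alpha(t))$ is a positive integer.
\item We use the Legendre transforms
\[
L(w,s)=\max_n\big(ns-v(c_n(w))\big)=\int_0^sZ(w,\sigma)\,d\sigma,\qquad L_0(s)=\max_n\big(ns-H(n)\big).
\]
By \eqref{E:simplex}, $L_0(s)=\frac\gamma{d+1}s^{d+1}+O(s^d)$ for $s\geq 1$.
\end{enumerate}

\section{Abstract overconvergent and classical forms}\label{Sec:forms}

In this section we recall the spaces of forms attached to a free augmented module $\tH$, and define the norms used later.

\subsection{Iwahori subgroups}
Let $\QQ_q\subset E$ be an unramified extension of $\QQ_p$ splitting $G$. Choose Chevalley root vectors $X_\alpha$ over $\QQ_q$ that are permuted up to sign by the Galois group. Let $\gotha$ be the space of Galois invariants in $X_*(T)\otimes\RR$. Define $\nu\in\gotha$ by $\langle\mu,\nu\rangle=v(\mu(t))$ for all weights $\mu$.

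Call $y\in\gotha$ \emph{generic} if $\alpha(y)\notin\ZZ$ for all roots $\alpha$. For generic $y$, let $N_y$ be the group of $\QQ_p$-rational elements in the group generated by
\[
\exp(zX_\alpha),\qquad z\in\QQ_q,\quad v(z)\ge\alpha(y),\quad\alpha\in\Phi^+ .
\]
Define $\bar N_y$ in the same way with the negative roots. The same inequalities define lattices $\gothn_y$ and $\bar\gothn_y$ in the Lie algebra $\gothg$. Put $\gothg_y=\gothn_y\oplus\gotht_0\oplus\bar\gothn_y$, where $\gotht_0$ is the Lie algebra of $T$ over $\ZZ_p$. We use the following standard facts from Bruhat--Tits theory \cite{KP}.
\begin{itemize}
\item The product $I_y=N_yT^\circ\bar N_y$ is a group. It depends only on the alcove containing $y$, and is conjugate to $I$. We fix a generic $x$ with $I=I_x$.
\item For an integer $a\ge1$, the group $\exp(p^a\gothg_y)$ is normal in $I_y$. Put $N_{y,a}=\exp(p^a\gothn_y)$ and $\bar N_{y,a}=\exp(p^a\bar\gothn_y)$. Then
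\[
J_{y,a}:=T^\circ\exp(p^a\gothg_y)=N_{y,a}T^\circ\bar N_{y,a}
\]
has index $p^{2ad}$ in $I_y$.
\item Conjugation by $t$ carries the objects attached to $y$ to those attached to $y+\nu$.
\end{itemize}

\subsection{Abstract forms}\label{S:forms}
Let $\Pi$ be the Banach space of continuous $\calO$-linear maps $\tH\to E$. The group $G(\QQ_p)$ acts on $\Pi$ by isometries. For each generic $y$, there is an isometry $\Pi\cong\mathcal C^0(I_y;E)^r$ under which $I_y$ acts by right translation.

The space $\rmS^\dagger(\kappa)$ of \emph{overconvergent forms of weight $\kappa$} consists of the locally analytic vectors of $\Pi$ that are fixed by $N_x$ and on which $T^\circ$ acts by $\kappa$. Here scalars are extended to a complete field containing the values of $\kappa$. Thus $\rmS^\dagger(\kappa)$ is a sum of $r$ copies of the space of locally analytic functions on $\bar N_x$. We put
\begin{equation}\label{E:Ut}
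U_t\varphi=\sum_{n\in N_x/tN_xt^{-1}}nt\varphi .
\end{equation}
Let $V_\lambda$ be the irreducible representation of $G_E$ with highest weight $\lambda$. Evaluation at a highest weight vector embeds the space of \emph{classical forms} $\Hom_I(V_\lambda,\Pi)$ in $\rmS^\dagger(\lambda)$.

\begin{proposition}\label{P:standard}
\begin{enumerate}
\item The nonzero eigenvalues of $U_t$ on $\rmS^\dagger(\kappa_w)$, with their multiplicities, are the reciprocal zeros of an entire series $C(w,X)=\sum c_n(w)X^n$, where $c_0=1$ and $c_n\in\calO\llbracket w\rrbracket$.
\item The subspace $\Hom_I(V_\lambda,\Pi)$ is stable under $U_t$. It contains every generalized eigenvector of slope less than $\min_{\alpha\in\Phi^+}\langle\lambda,\alpha^\vee\rangle+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
These are the usual Fredholm theory and classicality criterion. See \cite[\S\S\,4.2 and 4.4]{Emerton} for abstract $\Pi$, and \cite{Chenevier,Loeffler} for definite groups. The $c_n$ are analytic on the open disk. They are bounded by $1$ because $U_t$ preserves the unit ball of $\Pi$, so they lie in $\calO\llbracket w\rrbracket$.
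\end{proof}

\begin{notation}
Choose a lattice in $V=V_\lambda$ that is a sum of weight spaces and is stable under all $X_\alpha^j/j!$. Let $(b_i)$ be a basis of it, with $b_i$ of weight $\mu_i$. For any $y\in\gotha$, define valuations on $V$ and on $\Hom(V,\Pi)$ by
\[
v_y\Big(\sum a_ib_i\Big)=\min_i\big(v(a_i)+\langle\lambda-\mu_i,y\rangle\big),\qquad
v_y(f)=\min_i\big(v(f(b_i))-\langle\lambda-\mu_i,y\rangle\big).
\]
The second is the operator valuation attached to the first, and is a concave function of $y$. We call $\langle\lambda-\mu,\nu\rangle\ge0$ the \emph{degree} of the weight $\mu$.

Let $G(\QQ_p)$ act on $\Hom(V,\Pi)$ by $g\cdot f=g\circ f\circ g^{-1}$, and put $t*f=\lambda(t)\,t\cdot f$. Then
\begin{equation}\label{E:shift}
v_{y+\nu}(t*f)=v_y(f).
\end{equation}
For a compact open subgroup $J$ with a finite order character $\chi$, put
\[
\rmS(J,\chi)=\{f\in\Hom(V,\Pi): g\cdot f=\chi(g)f\text{ for all }g\in J\}.
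\]
\end{notation}

\begin{lemma}\label{L:basis}
Let $y'$ be generic.
\begin{enumerate}
\item The group $I_{y'}$ preserves $v_y$ for every $y$ in the closure of the alcove of $y'$.
\item Let $J\subset I_{y'}$ be open. Then $\rmS(J,\chi)$ has a basis $(f_j)$ labeled by weights $\mu_j$, each $\mu$ occurring $r[I_{y'}:J]\dim V(\mu)$ times, such that
\[
v_y\Big(\sum a_jf_j\Big)=\min_j\big(v(a_j)-\langle\lambda-\mu_j,y\rangle\big)
\]
for every $y$ for which $J$ preserves $v_y$ on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operator $z^jX_\alpha^j/j!$ raises $v_y$ by at least $j(v(z)-\alpha(y))$. Hence the generators of $I_{y'}$ and their inverses do not lower $v_y$.

(2) Write $\Pi=\mathcal C^0(J;E)^{r[I_{y'}:J]}$. For $f\in\rmS(J,\chi)$, $b\in V$ and $g\in J$ we have $f(b)(g)=\chi(g)f(gb)(1)$. So evaluation at $1$ identifies $\rmS(J,\chi)$ with a sum of copies of the dual of $V$. It is an isometry for $v_y$ when $J$ preserves $v_y$ on $V$. Take the basis dual to $(b_i)$ in each copy.
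\end{proof}

\section{The ghost polygon is a lower bound}\label{Sec:lower}

We prove Theorem~\ref{T:local}\,(1) first on $p\ZZ_p$, and then on the whole disk.

\begin{proposition}\label{P:hodge}
We have $v(c_n(b))\ge H(n)$ for all $n$ and all $b\in p\ZZ_p$.
\end{proposition}

\begin{proof}
We first treat the classical space $\rmS(I_x,1)$ of a dominant weight $\lambda$. On it, $U_t$ is the composite
\[
\rmS(I_x,1)\xrightarrow{\ t*\ }\rmS(I_{x+\nu},1)\xrightarrow{\ \sum_{n\in N_x/N_{x+\nu}}n\ }\rmS(I_x,1).
\]
By \eqref{E:shift}, the first map is an isometry from $v_x$ to $v_{x+\nu}$.

To factor the second map, choose $1=\tau_0>\tau_1>\dots>\tau_l=0$ such that the points $y_i=x+\tau_i\nu$ with $0<i<l$ are the nongeneric points of the segment from $x+\nu$ to $x$. Let $I_i=N_iT^\circ\bar N_i$ be the group attached to the open segment $(y_{i-1},y_i)$. Then $N_i\subset N_{i+1}$ and $\bar N_i\supset\bar N_{i+1}$. So $N_{i+1}/N_i=I_{i+1}/(I_i\cap I_{i+1})$, and summing over this set gives a map
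\[
\rmS(I_i,1)\to\rmS(I_{i+1},1).
\]
It does not lower $v_{y_i}$, by Lemma~\ref{L:basis}\,(1). The composite of these maps is the sum over $N_x/N_{x+\nu}$.

Let $H_\lambda(n)$ be the sum of the $n$ smallest degrees of weights of $V_\lambda^{\oplus r}$. By Lemma~\ref{L:basis}\,(2), changing $v_{y_{i-1}}$ to $v_{y_i}$ on $\rmS(I_i,1)$ raises the valuation of each basis vector by $\tau_{i-1}-\tau_i$ times its degree. So on the $n$th exterior power it raises valuations by at least $(\tau_{i-1}-\tau_i)H_\lambda(n)$. Adding over $i$, we find that $\bigwedge^nU_t$ raises $v_x$ by at least $H_\lambda(n)$. Its trace therefore has valuation at least $H_\lambda(n)$. Since $V_\lambda$ is a quotient of a Verma module, $H_\lambda(n)\ge H(n)$.

Now take $\lambda=\lambda_0+k\omega$ with $(p-1)\mid k$. By Proposition~\ref{P:standard}\,(2), the nonclassical slopes exceed $k$, so $v(c_n(w_k))\ge\min(H(n),k)$. The points $w_k$ with $k\ge H(n)$ are dense in $p\ZZ_p$, and $c_n$ is continuous.
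\end{proof}

\begin{lemma}\label{L:twoconstants}
Let $f\in\calO\llbracket w\rrbracket$ and $A\ge0$. If $v(f(b))\ge A$ for all $b\in p\ZZ_p$, then $v(f(w))\ge A\,u(w)$ for all $w\in\gothm_{\CC_p}$.
\end{lemma}

\begin{proof}
Repeated division gives $f=\sum_{j\ge0}a_j\prod_{i=0}^{j-1}(w-pi)$ with $a_j\in\calO$. Then $f(pz)=\sum a_jp^jj!\binom zj$, and Mahler's theorem gives
\[
v(a_j)\ge\max\Big(0,\ A-\frac{pj}{p-1}\Big).
\]
Fix $w$ and $\rho>0$, and put $\theta=\frac{p-1}p\int\min(v(w-b),\rho)\,db$. Since $0\leq\theta\leq1$, we have $v(a_j)\ge\theta\big(A-\frac{pj}{p-1}\big)$. The function $i\mapsto\min(v(w-pi),\rho)$ is periodic with mean $\frac{p\theta}{p-1}$. So
\[
v\Big(\prod_{i<j}(w-pi)\Big)\ge\frac{pj\theta}{p-1}-C_\rho
\]
with $C_\rho$ independent of $j$. Hence $v(f(w))\ge\theta A-C_\rho$. Applying this to the powers of $f$ removes $C_\rho$. Finally let $\rho\to\infty$.
\end{proof}

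\begin{proof}[Proof of Theorem~\ref{T:local}\,(1)]
Proposition~\ref{P:hodge} and Lemma~\ref{L:twoconstants} give
\begin{equation}\label{E:upper}
v(c_n(w))\ge u(w)H(n),\qquad\text{and hence}\qquad L(w,u(w)s)\le u(w)L_0(s).\qedhere
\end{equation}
\end{proof}

\section{Slopes at wildly ramified weights}\label{Sec:wild}

In this section we find a weight in the disk at which \eqref{E:upper} is close to an equality.

\begin{notation}
For the rest of the paper, put $a=2e$ and $m=2a$, and fix a root of unity $\zeta\in E$ of order $p^m$. Let $k$ be a large integer divisible by $p-1$. Put
\[
\lambda=\lambda_0+k\omega,\qquad\varepsilon(\tau)=\zeta^{\log\omega(\tau)/p},\qquad w_k^*=\zeta\exp(pk)-1 .
\]
Then $\kappa_{w_k^*}=\lambda\varepsilon$. We have $v(w_k^*)=\rho_*:=1/(p^m-p^{m-1})$ and $u(w_k^*)=p^{-m}$.
\end{notation}

\subsection{A space of classical forms}
We use a principal series type in the sense of Roche \cite{Roche}, and check directly what we need. Let $\xi:\gothg\to\QQ_p$ be the derivative of $\omega$ on the Lie algebra of $T$, extended by zero on the root spaces. For generic $y$ we have $\lceil\alpha(y)\rceil+\lceil-\alpha(y)\rceil=1$, and $\xi([X_\alpha,X_{-\alpha}])=\pm\langle\omega,\alpha^\vee\rangle$ is a unit by Hypothesis~\ref{H:omega}. Therefore $\xi([\gothg_y,\gothg_y])\subset p\ZZ_p$, and
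\begin{equation}\label{E:perfect}
\gothn_y\times\bar\gothn_y\to\ZZ_p,\quad(X,Y)\mapsto\xi([X,Y])/p\qquad\text{is a perfect pairing.}
\end{equation}
By the Campbell--Hausdorff formula, $\exp(X)\mapsto\zeta^{\xi(X)/p}$ is a character of $\exp(p^a\gothg_y)$. It is invariant under conjugation by $T^\circ$, and agrees with $\varepsilon$ where both are defined. So the two combine to a character of $J_{y,a}$, again written $\varepsilon$, which is trivial on $N_{y,a}$ and $\bar N_{y,a}$. Put
\[
\rmS_k=\rmS(J_{x,a},\varepsilon),\qquad\rmS_k'=\rmS(J_{x+\nu,a},\varepsilon).
\]
The dimension of $\rmS_k$ is $rp^{md}\dim V_\lambda$, which has order of magnitude $k^d$ by Weyl's formula. As in the proof of Proposition~\ref{P:hodge}, there are trace maps
\[
\Tr=\sum_{n\in N_{x,a}/N_{x+\nu,a}}n:\ \rmS_k'\to\rmS_k,\qquad
\Tr'=\sum_{\bar n\in\bar N_{x+\nu,a}/\bar N_{x,a}}\bar n:\ \rmS_k\to\rmS_k' .
\]
Each sum has $p^e$ terms. Define an operator $U$ on $\rmS_k$ by $Uf=\Tr(t*f)$.

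\begin{lemma}\label{L:AL}
We have $\Tr'\circ\Tr=p^e$. The operator $U$ is invertible, and its slopes form a submultiset of the slopes of $C(w_k^*,-)$.
\end{lemma}

\begin{proof}
Let $n=\exp X\in N_{x,a}$ and $\bar n=\exp Y\in\bar N_{x+\nu,a}$. We have $p^e\gothg_x\subset\gothg_{x+\nu}$ and $p^e\gothg_{x+\nu}\subset\gothg_x$. Hence
\[
\Ad(n^{-1})Y-Y\in p^{2a-e}\gothg_x\subset p^a\gothg_{x+\nu},\qquad
\Ad(n^{-1})Y\equiv Y-[X,Y]\pmod{p^{3a-e}\gothg_x}.
\]
Thus $n^{-1}\bar nn\in J_{x+\nu,a}$. Since $3a-e\ge m+1$, we get $\varepsilon(n^{-1}\bar nn)=\zeta^{-\xi([X,Y])/p}$. By \eqref{E:perfect}, this character of $\bar n$ is trivial on $\bar N_{x,a}$, and it is trivial on $\bar N_{x+\nu,a}$ exactly when $n\in N_{x+\nu,a}$. So for $f\in\rmS_k'$,
\[
\Tr'\Tr f=\sum_n\Big(\sum_{\bar n}\varepsilon(n^{-1}\bar nn)\Big)\,n\cdot f=p^ef .
\]
In particular $U$ is invertible.

Evaluation at the highest weight vector embeds $\rmS_k$ in the $N_{x,a}$-invariant locally analytic vectors of weight $\lambda\varepsilon$. It turns $U$ into the operator \eqref{E:Ut} with $N_{x,a}$ in place of $N_x$. Summing over $N_x/N_{x,a}$ then gives a map $\rmS_k\to\rmS^\dagger(\lambda\varepsilon)$ that intertwines $U$ and $U_t$. If $t^jN_xt^{-j}\subset N_{x,a}$, then $U^j$ factors through this map. So the map is injective.
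\end{proof}

For nonzero $f\in\rmS_k$, put $\deg f=v_x(f)-v_{x+\nu}(f)$. The groups $J_{x,a}$ and $J_{x+\nu,a}$ lie in $I_x\cap I_{x+\nu}$, so they preserve both $v_x$ and $v_{x+\nu}$. Let $\rmS_k(h)$ be the span of the basis vectors of Lemma~\ref{L:basis}\,(2) whose weights have degree at most $h$. That lemma shows that $\deg f\le h$ for nonzero $f\in\rmS_k(h)$.

\begin{lemma}\label{L:drift}
For nonzero $f\in\rmS_k$ and every integer $\ell\ge1$,
\[
0\le v_x(U^\ell f)-v_x(f)\le\ell\,(\deg f+e\ell).
\]
\end{lemma}

\begin{proof}
Neither $\Tr$ nor $\Tr'$ lowers $v_x$ or $v_{x+\nu}$. By \eqref{E:shift},
\[
v_x(Uf)\ge v_{x-\nu}(f)\ge v_x(f),\qquad v_{x+\nu}(Uf)\ge v_x(f).
\]
By Lemma~\ref{L:AL} and the concavity of $y\mapsto v_y(f)$,
\[
v_x(Uf)\le v_x(\Tr'Uf)=v_{x-\nu}(f)+e\le v_x(f)+\deg f+e .
\]
Together these give $\deg Uf\le\deg f+e$. The lemma follows by induction on $\ell$.
\end{proof}

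Lemma~\ref{L:drift} determines the size of $U^\ell$ to first order as long as $\ell=o(k)$. To pass to eigenvalues, we need the eigenspaces not to be extremely close to one another.

\begin{definition}\label{D:separated}
We call $\tH$ \emph{separated} if, for all large $k$ divisible by $p-1$, the space $\rmS_k$ contains after extension of scalars a direct sum $W=\bigoplus_iW_i$ of $U$-stable subspaces such that:
\begin{enumerate}
\item $\dim W_i\le C_0$, with $C_0$ independent of $i$ and $k$;
\item the codimension of $W$ is $O(k^{d-1/3})$;
\item each projection $W\to W_i$ lowers $v_x$ by at most $B$, where $B=O(k^{4/3}\ln k)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{P:wild}
For each large integer $s$ there is a $k$ for which the following hold.
\begin{enumerate}
\item For any $\tH$, we have $L(w_k^*,s/p^m)\gg s^{d+1}$.
\item If $\tH$ is separated, then $p^mL(w_k^*,s/p^m)\ge L_0(s)-O(s^{d+3/4})$.
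\end{enumerate}
\end{proposition}

\begin{proof}
(1) All weights of $V_\lambda$ have degree $O(k)$. Applying Lemma~\ref{L:drift} to an eigenvector shows that every slope on $\rmS_k$ is at most $C_1k$, for a constant $C_1$. Take $k$ as large as possible with $2C_1k\le s/p^m$. Then $L(w_k^*,s/p^m)\ge C_1k\dim\rmS_k\gg s^{d+1}$.

(2) Take $s\le k<s+p$. Let $0\le h\le k$, and put $\ell=\lceil k^{2/3}\rceil$. For $\sigma\ge0$, let $W^{>\sigma}=\bigoplus W_i^{>\sigma}$ be the part of $W$ of slope greater than $\sigma$. By the Cayley--Hamilton theorem, on $W_i^{>\sigma}$ we have $U^\ell=\sum_{j<C_0}a_jU^j$ with $v(a_j)\ge(\ell-C_0)\sigma$. Since $U$ does not lower $v_x$, condition (3) gives
\[
v_x(U^\ell f)-v_x(f)\ge(\ell-C_0)\sigma-B\qquad(0\ne f\in W^{>\sigma}).
\]
Take $\sigma=h+C_2k^{2/3}\ln k$ with a large constant $C_2$. Then the right side exceeds $\ell(h+e\ell)$, so Lemma~\ref{L:drift} implies $W^{>\sigma}\cap\rmS_k(h)=0$. Therefore
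\[
Z(w_k^*,\sigma)\ge\dim W-\dim W^{>\sigma}\ge\dim\rmS_k(h)-O(k^{d-1/3}).
\]
In degrees at most $k$, the module $V_\lambda$ has the same weight multiplicities as the Verma module. So $\dim\rmS_k(h)=p^{md}\,\#\{n:h_n\le h\}$. By \eqref{E:simplex},
\[
Z(w_k^*,\sigma)\ge p^{md}\gamma\sigma^d-O(k^{d-1/3}\ln k)\qquad(0\le\sigma\le k),
\]
the bound being trivial for $\sigma<C_2k^{2/3}\ln k$. Now integrate from $0$ to $s/p^m$. Note that (2) implies (1) for this choice of $k$.
\end{proof}

\section{Separation of Hecke eigenspaces}\label{Sec:global}

This section contains the only global argument of the paper.

\begin{proposition}\label{P:separated}
The completed homology of a definite classical group $\mathbf G$ is separated.
\end{proposition}

\subsection{Recollection of the endoscopic classification}\label{S:inputs}
Fix an isomorphism $\overline\QQ_p\cong\CC$. To $f\in\rmS_k$ attach the function $\phi$ on $\mathbf G(\AAA_{F,f})$, with values in the dual of $V_\lambda$, given by $\phi(g)(b)=f(g_p^{-1}b)(g)$. This identifies $\rmS_k$ with the space of functions satisfying
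\begin{equation}\label{E:algebraic}
\phi(\delta gk^pj)=\varepsilon(j)\,\delta\phi(g)\qquad(\delta\in\mathbf G(F),\ k^p\in K^p,\ j\in J_{x,a}).
\end{equation}
This is a space of classical automorphic forms whose level does not depend on $k$.

Let $D$ be the dimension of the standard representation of the dual group. Let $\Sigma$ be a finite set of rational primes containing $p$, all primes up to $4D^4$, and all primes at which $F$, $\mathbf G$ or $K^p$ is ramified. For a prime $\mathfrak l$ of $F$ not above $\Sigma$, let $T_{\mathfrak l}$ be the Hecke operator whose Satake transform is $(\mathrm N\mathfrak l)^{c}$ times the trace of the standard representation. Here $c$ is the usual half-integer that makes $T_{\mathfrak l}$ an integral combination of double cosets. For an ideal $\gothd=\prod\mathfrak l^{n_{\mathfrak l}}$ prime to $\Sigma$, put $T^{\gothd}=\prod T_{\mathfrak l}^{n_{\mathfrak l}}$.

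For large $k$ there is a decomposition $\rmS_k\otimes\CC=\bigoplus_{\psi\in\Psi}\rmS_k[\psi]$ into nonzero $U$-stable subspaces, with the following properties.
\begin{enumerate}
\item[(a)] Each $\psi$ is an isobaric sum of pairwise distinct self-dual cuspidal representations of groups $\GL_{D_i}(\AAA_F)$, with $\sum D_i=D$. They are tempered at all finite places and unramified outside $\Sigma$.
\item[(b)] The operator $T_{\mathfrak l}$ acts on $\rmS_k[\psi]$ by $(\mathrm N\mathfrak l)^ca_{\mathfrak l}(\psi)$, where $a_{\mathfrak l}$ denotes the trace of the Satake parameter.
\item[(c)] The analytic conductors of the constituents of $\psi$ are $k^{O(1)}$.
\item[(d)] The dimension of $\rmS_k[\psi]$ is bounded independently of $k$ and $\psi$.
\end{enumerate}
We indicate the sources. Every automorphic representation of $\mathbf G$ has an Arthur parameter. Those with generic parameter occur with multiplicity one, and their local components lie in the corresponding local packets. This is \cite{Ishimoto} for orthogonal groups and \cite{Taibi} for our symplectic groups, both building on \cite{Arthur}.

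Since $\langle\lambda,\alpha^\vee\rangle\ge k$, any two eigenvalues of the infinitesimal character in the standard representation differ by more than $1$. So the parameters that occur are generic, and their constituents are regular algebraic up to twist. They are therefore tempered at the finite places; see \cite{Caraiani} and \cite[Theorem 2.1.1]{BLGGT}. This gives (a) and (b).

A tempered representation with a vector fixed by a given compact open subgroup occurs in the induction of a unitary unramified twist of one of finitely many discrete series of Levi subgroups \cite{Waldspurger}. The local correspondence is compatible with such induction, so the finite conductors are bounded. The archimedean parameters are $O(k)$. This gives (c). Finally, tempered packets have bounded size and contain at most one spherical member at places outside $\Sigma$. With uniform admissibility \cite{Bernstein}, this gives (d).

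\begin{lemma}\label{L:span}
There is a constant $A$ such that the operators $T^\gothd$ with $\mathrm N\gothd\le k^A$, viewed as functions on $\Psi$, span $\CC^\Psi$.
\end{lemma}

\begin{proof}
The argument is a variant of the near-orthogonality method of Duke and Kowalski \cite{DK}. Let $\pi$ be a constituent of some element of $\Psi$, and let $\psi\in\Psi$. Consider
\[
\mathcal D(z)=\prod_{\mathfrak l\nmid\Sigma}\big(1+a_{\mathfrak l}(\pi)a_{\mathfrak l}(\psi)(\mathrm N\mathfrak l)^{-z}\big).
\]
By temperedness and the choice of $\Sigma$, the quotient of $\mathcal D(z)$ by the finite Rankin--Selberg $L$-function of $\pi\times\psi$ is holomorphic on $\operatorname{Re}z\ge\frac34$. Its absolute value there lies between two positive constants.

If $\pi$ is not a constituent of $\psi$, then $\mathcal D$ has no pole in this half-plane. Otherwise its only pole is a simple one at $z=1$. In that case the absolute value of the residue lies between $k^{-A_1}$ and $k^{A_1}$ for a constant $A_1$. The upper bound follows from (c) and the convexity bound. The lower bound follows from (c) and Brumley's theorem \cite{Brumley}, which bounds the value or residue at $1$ of a Rankin--Selberg $L$-function from below by a negative power of the analytic conductors.

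Choose a smooth function $\beta\ge0$ supported in $[1,2]$ with integral $1$. For $Y\ge1$ put
\[
\Theta_\pi=\frac1Y\sum_{\gothd}\beta\Big(\frac{\mathrm N\gothd}Y\Big)\Big(\prod_{\mathfrak l\mid\gothd}a_{\mathfrak l}(\pi)\Big)(\mathrm N\gothd)^{-c}\,T^\gothd,
\]
the sum being over squarefree $\gothd$ prime to $\Sigma$. Apply Mellin inversion and move the contour to $\operatorname{Re}z=\frac34$. After enlarging $A_1$, the convexity bound gives
\[
\Theta_\pi(\psi)=\Res_{z=1}\mathcal D(z)+O(k^{A_1}Y^{-1/4}).
\]
For $\psi'\in\Psi$, let $\Theta_{\psi'}$ be the product of the $\Theta_\pi$ over the constituents $\pi$ of $\psi'$. If $\psi\ne\psi'$, one of these is not a constituent of $\psi$. So when $Y$ is a large power of $k$,
\[
|\Theta_{\psi'}(\psi')|\gg k^{-DA_1},\qquad|\Theta_{\psi'}(\psi)|\ll k^{DA_1}Y^{-1/4}\quad(\psi\ne\psi').
\]
Since $\#\Psi=O(k^d)$, the matrix $(\Theta_{\psi'}(\psi))$ is strictly diagonally dominant when $Y$ is a sufficiently large fixed power of $k$. So the $\Theta_{\psi'}$ span $\CC^\Psi$. They are combinations of the $T^\gothd$ with $\mathrm N\gothd\le(2Y)^D$.
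\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:separated}]
Put $M=\#\Psi$. By Lemma~\ref{L:span}, there are ideals $\gothd_1,\dots,\gothd_M$ of norm at most $k^A$ such that the matrix $P=(T^{\gothd_i}(\psi))_{i,\psi}$ is invertible. The operators $T^\gothd$ preserve the unit ball of $\Pi$. So they do not lower $v_x$, and the entries of $P$ have nonnegative valuation. We claim that
\begin{equation}\label{E:disc}
v(\det P)=O(Mk\ln k).
\end{equation}

Let $F'$ be a number field that contains $\zeta$ and splits $\Res_{F/\QQ}\mathbf G$. It does not depend on $k$. By \eqref{E:algebraic}, the space $\rmS_k$ and the operators $T_{\mathfrak l}$ are defined over $F'$. By Lemma~\ref{L:span}, the set $\Psi$ is in bijection with the set of eigensystems of these operators. So the Galois group of $F'$ permutes the columns of $P$, and $(\det P)^2\in F'$.

Since $\mathbf G$ is compact at infinity, every complex conjugate of an eigenvalue of $T_{\mathfrak l}$ is at most $(\mathrm N\mathfrak l)^{O(1)}$ in absolute value. At a place of $F'$ above a prime $p'$, replace $\phi(g)$ by $g_{p'}^{-1}\phi(g)$, and consider the functions with values in a lattice stable under the level at $p'$. The operator $T_{\mathfrak l}$ preserves them if $\mathfrak l\nmid p'$, and multiplies their size by at most $p'^{\,O(k)}$ if $\mathfrak l\mid p'$. So for a fixed positive integer $C$, the number $(\det P)^2\prod_i(\mathrm N\gothd_i)^{Ck}$ is a nonzero integer of $F'$. All of its conjugates are $\exp(O(Mk\ln k))$. Taking its norm to $\QQ$ proves \eqref{E:disc}.

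Let $0\leq s_1\le\dots\le s_M$ be the valuations of the elementary divisors of $P$, and put $j=M-\lfloor Mk^{-1/3}\rfloor$. By \eqref{E:disc},
\[
s_j\le\frac{v(\det P)}{M-j+1}=O(k^{4/3}\ln k).
\]
Choose a $j\times j$ submatrix $P'$ whose determinant has valuation $s_1+\dots+s_j$. Its minors of size $j-1$ have valuation at least $s_1+\dots+s_{j-1}$. So the entries of $P'^{-1}$ have valuation at least $-s_j$.

Let $\Psi'$ be the set of columns of $P'$, and put $W=\bigoplus_{\psi\in\Psi'}\rmS_k[\psi]$. Each projection $W\to\rmS_k[\psi]$ is a combination of the $T^{\gothd_i}$ whose coefficients are entries of $P'^{-1}$. This gives condition (3) of Definition~\ref{D:separated}. Conditions (1) and (2) follow from (d) and $M=O(k^d)$.
\end{proof}

\section{Slopes over the whole weight disk}\label{Sec:disk}

We now show that if Lemma~\ref{L:twoconstants} is nearly sharp at one point, then it is nearly sharp at every point that is not very close to a zero of $f$. We then prove the main results.

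\begin{notation}
For nonzero $f\in\calO\llbracket w\rrbracket$, Weierstrass preparation gives
\begin{equation}\label{E:weierstrass}
v(f(w))=\mu(f)+\sum_zv(w-z).
\end{equation}
Here $\mu(f)\ge0$, and $z$ runs with multiplicity over the finitely many zeros of $f$ in $\gothm_{\CC_p}$. Put $\delta_f(w)=\max_zv(w-z)$, or $0$ if there are no zeros. Write
\[
\mathrm B(w,\rho)=\{z:v(z-w)\ge\rho\},\qquad\mathrm B^\circ(w,\rho)=\{z:v(z-w)>\rho\}.
\]
\end{notation}

\begin{lemma}[Harnack inequality]\label{L:harnack}
Let $f\in\calO\llbracket w\rrbracket$ and $A,R\ge0$. Suppose that $v(f)\ge A$ on $p\ZZ_p$, and that $p^mv(f(w^*))\le A+R$ for some $w^*$ of valuation $\rho_*$. Define a signed measure on $\gothm_{\CC_p}$ by
\[
\eta=(\text{counting measure of the zeros of }f)-\tfrac{p-1}pA\,db .
\]
Then, for every integer $j\ge1$:
\begin{enumerate}
\item $|\eta(\mathrm B(b,j))|\ll p^{2j}R$ for all $b\in p\ZZ_p$;
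\item for every $w\in\gothm_{\CC_p}$ that is not a zero of $f$,
\[
v(f(w))-A\,u(w)\ll_w(p^{2j}R+p^{-j}A)\,(1+\delta_f(w)).
\]
\end{enumerate}
The constant in \textup{(2)} is uniform for $w\in p\ZZ_p$.
\end{lemma}

\begin{proof}
For $b\in\gothm_{\CC_p}$ and $\rho\ge0$, put
\[
g(b,\rho)=\mu(f)+\int\min(v(b-z),\rho)\,d\eta(z).
\]
For rational $\rho>0$, this equals $v(f(w'))-Au(w')$ for all $w'\in\mathrm B(b,\rho)$ outside finitely many residue disks. So $g\ge0$ by Lemma~\ref{L:twoconstants}. The left and right derivatives of $g(b,-)$ at $\rho$ are $\eta(\mathrm B(b,\rho))$ and $\eta(\mathrm B^\circ(b,\rho))$. If $b\in p\ZZ_p$, then $g(b,-)$ is concave between consecutive integers, because the contribution of $db$ is affine there.

Put $g_{\max}(\rho)=\max_{b\in p\ZZ_p}g(b,\rho)$. The hypothesis at $w^*$ gives
\[
g_{\max}(\rho_*)=g(0,\rho_*)\le v(f(w^*))-p^{-m}A\le R .
\]
Let $\mathcal P$ consist of the nonnegative integers and $\rho_*$. If $w\notin p\ZZ_p$, add to it the number $\rho_w=\max_{b\in p\ZZ_p}v(w-b)$. Let $\rho^-<\rho<\rho^+$ be consecutive elements of $\mathcal P$, and let $\epsilon$ be the smaller of the two gaps. For $b\in p\ZZ_p$, concavity and $g\geq0$ give
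\[
\eta(\mathrm B(b,\rho))\le g_{\max}(\rho)/\epsilon,\qquad
\eta(\mathrm B^\circ(b,\rho))\ge-g_{\max}(\rho)/\epsilon .
\]
The disk $\mathrm B(b,\rho)$ is a disjoint union of disks $\mathrm B^\circ(b',\rho)$. At most $p$ of them meet $p\ZZ_p$, and the others have nonnegative measure. Hence
\begin{equation}\label{E:balance}
|\eta(\mathrm B(b,\rho))|,\ \ |\eta(\mathrm B^\circ(b',\rho))|\ \le\ (p+1)\,g_{\max}(\rho)/\epsilon
\qquad\text{for all }b'\in\mathrm B(b,\rho).
\end{equation}
A concave function lies below its tangents, and the gaps are at most $1$. So
\[
g_{\max}(\rho^\pm)\le\big(1+(p+1)/\epsilon\big)\,g_{\max}(\rho).
\]
All but finitely many gaps equal $1$, and $p+2\le p^2$. Starting from $\rho_*$, we obtain $g_{\max}(\rho)\ll_{\mathcal P}p^{2\rho}R$ for $\rho\in\mathcal P$. With \eqref{E:balance}, this proves (1).

If $w\notin p\ZZ_p$, then \eqref{E:weierstrass} and \eqref{E:balance} give
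\[
v(f(w))-Au(w)\le g_{\max}(\rho_w)+\eta(\mathrm B^\circ(w,\rho_w))\,\delta_f(w)\ll_wR\,(1+\delta_f(w)).
\]
If $w\in p\ZZ_p$, then $v(f(w))-Au(w)$ is at most $g_{\max}(j)$ plus $\delta_f(w)$ times the number of zeros in $\mathrm B(w,j)$. By (1), this number is $O(p^{2j}R+p^{-j}A)$.
\end{proof}

\subsection{The exceptional set}\label{S:exceptional}
For each large integer $s$, let $w^*=w_k^*$ be given by Proposition~\ref{P:wild}. Choose $n=n_s$ attaining the maximum in $L(w^*,s/p^m)$, and put $f_s=c_{n_s}$. By \eqref{E:upper},
\begin{equation}\label{E:choice}
H(n)\le p^mv(f_s(w^*))=ns-p^mL(w^*,s/p^m).
\end{equation}
Proposition~\ref{P:wild}\,(1) now gives $n\gg s^d$. Since $2ns-L_0(2s)\le H(n)\le ns$, we also have $n\ll s^d$. In particular
\begin{equation}\label{E:size}
H(n)\ll s^{d+1},\qquad\mu(f_s)+\sum_z\min(v(z),\rho_*)\le v(f_s(w^*))\ll s^{d+1}.
\end{equation}
Let $\mathcal E$ be the set of $w$ such that $\delta_{f_s}(w)>(\ln s)^2$ for infinitely many $s$. For fixed $\rho>0$, \eqref{E:size} shows that $f_s$ has $O_\rho(s^{d+1})$ zeros in $\mathrm B(0,\rho)$. The series $\sum_ss^{d+1}p^{-\epsilon(\ln s)^2}$ converges for every $\epsilon>0$. So each $\mathcal E\cap\mathrm B(0,\rho)$ has Hausdorff dimension zero, and hence so does $\mathcal E$.

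\begin{proof}[Proof of Theorem~\ref{T:local}\,(2)]
The upper bound holds for every $w$, by \eqref{E:upper} and $sZ(w,s)\le L(w,2s)$.

Let $w\notin\mathcal E$ and let $s$ be large. A zero $z$ of $f_s$ with $v(z)<\min(v(w),\rho_*)$ contributes $v(z)$ to \eqref{E:weierstrass}. There are $O_w(s^{d+1})$ other zeros, and each contributes at most $(\ln s)^2$. So \eqref{E:size} gives $v(f_s(w))\ll_ws^{d+1}(\ln s)^2$. This bounds the sum of the first $n_s\gg s^d$ slopes at $w$. At least half of them are therefore $O_w(s(\ln s)^2)$, which gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Propositions~\ref{P:separated} and \ref{P:wild}\,(2), there is $R=O(s^{d+3/4})$ such that \eqref{E:choice} becomes
\begin{equation}\label{E:sharp}
H(n)\le p^mv(f_s(w^*))\le ns-L_0(s)+R\le H(n)+R .
\end{equation}
So Lemma~\ref{L:harnack} applies to $f_s$ with $A=H(n)$, by Proposition~\ref{P:hodge}. Choose $j$ with $s^{1/12}\le p^j<ps^{1/12}$. Suppose that $\delta_{f_s}(w)\le(\ln s)^2$, and write $u=u(w)$. Then
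\[
v(f_s(w))\le u\,\big(ns-L_0(s)\big)+O_w\big(s^{d+11/12}(\ln s)^2\big).
\]
Hence
\[
L(w,us)\ge uL_0(s)-O_w\big(s^{d+11/12}(\ln s)^2\big).
\]
Put $\Delta=s^{23/24}$. Since $Z(w,-)$ is nondecreasing,
\[
\frac{L(w,us)-L(w,u(s-\Delta))}{u\Delta}\le Z(w,us)\le\frac{L(w,u(s+\Delta))-L(w,us)}{u\Delta}.
\]
Bound $L(w,u(s\pm\Delta))$ from above by \eqref{E:upper}. By \eqref{E:simplex}, the two difference quotients of $L_0$ are $\gamma s^d+O(\Delta s^{d-1})$. We conclude that
\begin{equation}\label{E:final}
Z(w,us)=\gamma s^d+O_w\big(s^{d-1/24}(\ln s)^2\big)\qquad\text{whenever }\delta_{f_s}(w)\le(\ln s)^2 .
\end{equation}
The constant is uniform for $w\in p\ZZ_p$. For $w\notin\mathcal E$, \eqref{E:final} holds for all large integers $s$. The theorem follows by monotonicity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
(1) The slopes of $U_t$ depend only on $\nu$, which takes countably many values. Remove the union of the corresponding exceptional sets. By Theorem~\ref{T:main} and partial summation, the integral of $\exp(-\langle-,y\rangle)$ against our measures tends to $r/\prod_{\alpha\in\Phi^+}\alpha(y)$ whenever $y$ is a positive multiple of some $\nu$. Such $y$ are dense in the open dominant chamber of $\gotha$, and the limit is the Laplace transform of the stated measure. The continuity theorem for Laplace transforms gives (1).

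(2) We have $H(n)\ge n(s\pm\Delta)-L_0(s\pm\Delta)$. With \eqref{E:sharp} this gives $\pm n\Delta\le L_0(s\pm\Delta)-L_0(s)+R$. So $n_s\sim\gamma s^d$, and $H(n_s)\gg s^{d+1}$. Now apply Lemma~\ref{L:harnack}\,(1).

(3) By \eqref{E:size}, the integers $k$ with $\delta_{f_s}(w_k)>(\ln s)^2$ lie in $O(s^{d+1})$ residue classes modulo $p^{\lfloor(\ln s)^2\rfloor}$. These classes contain $o(K)$ integers between $0$ and $K$. For the other $k$, \eqref{E:final} applies with $u=1$. When $k\ge s$, the slopes counted are classical by Proposition~\ref{P:standard}\,(2).
\end{proof}

\end{document}
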